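\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\usepackage[colorlinks,citecolor=blue]{hyperref}

\newcommand{\vol}{{\rm vol}}
\newcommand{\hvol}{{\widehat{\rm vol}}}
\newcommand{\ord}{{\rm ord}}
\newcommand{\wt}{{\rm wt}}
\newcommand{\gr}{{\rm gr}}
\newcommand{\Val}{{\rm Val}}
\newcommand{\Spec}{{\rm Spec}\,}
\newcommand{\Capa}{{\rm Cap}}
\newcommand{\Mod}{{\rm mod}}
\newcommand{\bin}{{\bf in}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\ep}{\epsilon}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
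\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{examp}[thm]{Example}

\begin{document}

\title{K-semistability is a critical volume-capacity inequality}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
C. Li proved that a $\bQ$-Fano variety is K-semistable exactly when the canonical valuation on its cone minimizes the normalized volume among $\bC^*$-invariant valuations. We replace the competing valuations by compact sets, and the cone by an arbitrary klt singularity. We show that a valuation $v$ is K-semistable if and only if the compact sets $K$ centered at the singularity satisfy
\[
\mu(K)\le C\exp\big(-(\hvol(v)/\Capa(K))^{1/n}\big),
\]
where $\mu$ is the canonical measure and $\Capa$ is the Monge-Amp\`ere capacity. There is no loss in the exponent, and the bound is attained up to the value of $C$. On isolated singularities, and on all klt cones whether K-semistable or not, the inequality holds for every compact set in a given bounded domain. In these two cases we deduce the Moser-Trudinger inequality at the critical exponent.
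\end{abstract}

\tableofcontents

\section{Introduction}

The normalized volume $\hvol(v)=A_X(v)^n\vol(v)$ links the K-stability of Fano varieties with the geometry of klt singularities. The main theorem of \cite{Li17} says that a $\bQ$-Fano variety $V$ is K-semistable if and only if $\ord_V$ minimizes $\hvol$ among the $\bC^*$-invariant valuations on a cone over $V$. The invariance was removed in \cite{LL19, LX20}. The valuative theory is now complete. Every klt singularity $x\in X$ has a minimizer, which is unique up to scaling and is characterized by K-semistability \cite{Blu18, LX18, Xu20, XZ21, XZ25}.

A quasi-monomial valuation records the exponential rates of a shrinking family of compact sets $K_t$. Their volume is about $e^{-A_X(v)t}$, and their Monge-Amp\`ere capacity is at most $\vol(v)t^{-n}$. So the quantity $|\log\mu(K)|^n\,\Capa(K)$ is a normalized volume for compact sets, and one can ask whether a K-semistable valuation is still minimizing in this larger class. Since $\mu$ is only defined up to a bounded factor, the natural form of the question allows a bounded error in $\log\mu(K)$. We call this the \emph{critical} inequality. A \emph{subcritical} inequality allows an error $\ep|\log\mu(K)|$.

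At a smooth point the valuative statement is the inequality of de Fernex-Ein-Musta\c{t}\u{a} \cite{dFEM04}. Its subcritical analytic form is due to Demailly \cite{Dem09} and \AA hag-Cegrell-Ko\l odziej-Pham-Zeriahi \cite{ACKPZ09}. Berman-Berndtsson \cite{BB22} proved critical inequalities on the ball of $\bC^n$ under circle symmetry. The symmetry was recently removed by Chen-Ma \cite{CM26} and by Deng-Wang-Wang-Zhou \cite{DWWZ26}. The latter also obtain the volume-capacity inequality with the best exponent, and the exponential Moser-Trudinger inequality, on strictly pseudoconvex domains of $\bC^n$. For an isolated klt singularity, Guedj-Trusiani \cite{GT23} proved subcritical Moser-Trudinger inequalities and conjectured that the threshold of uniform integrability is $\hvol(x,X)^{1/n}$. Darvas-Zhang \cite{DZ26} proved this conjecture. These results on singular spaces identify the supremum of the admissible exponents. They leave open whether the supremum is itself admissible.

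We prove the critical inequality on every klt singularity, for compact sets that are centered at the singular point in a sense modeled on the center of a valuation (Theorem \ref{main}). For isolated singularities and for cones we prove it for all compact sets. This includes all the cones considered in \cite{Li17}, and it gives the critical Moser-Trudinger inequality (Theorem \ref{thm-MT}). For other non-isolated singularities we have not been able to remove the centering condition.

The proof builds on the valuative theory and on the existence of Ricci-flat cone metrics, and does not reprove them. Several of its ideas come from elsewhere. We compute capacities by counting polynomials, using the theorem of Berman-Boucksom \cite{BBo10}. We then pass to leading terms, as is done for ideals in \cite{dFEM04, LX20} and for norms in \cite{Rum07, WN14}. Volumes are controlled by Berndtsson's convexity of Bergman kernels \cite{Ber06}, with weights of the kind used in \cite{BL16}. The log-concavity of invariant sublevel sets comes from \cite{BB14}, and the idea of integrating a lower bound for a Bergman kernel comes from \cite{BB22}.

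The main difficulty is that a degeneration of $X$ to a cone only gives information at the point $x$, while a compact set may be far from $x$ compared with its own size. We use the degeneration at a coarse scale, where the set cannot be told apart from $x$. Convexity then carries the estimate down to the scale of the set.

\section{Preliminaries}

Throughout, $X=\Spec R\subset\bC^N$ is a complex affine variety of dimension $n\ge2$ with klt singularities, and $\sigma$ is a nowhere vanishing section of $mK_X$. Every klt germ has such a representative. The measure $\mu=|\sigma\wedge\bar\sigma|^{1/m}$ on $X_{\rm reg}$ is locally finite on $X$ \cite{EGZ09}. We write $dd^c=\frac{i}{2\pi}\partial\bar\partial$, $a_+=\max\{a,0\}$ and $\|f\|_E=\sup_E|f|$, and we abbreviate plurisubharmonic to psh.

\subsection{Normalized volumes and degenerations to cones}

For a valuation $v\in\Val_{X,x}$ centered at a closed point $x$, let $\fa_\lambda(v)=\{f\in R;\ v(f)\ge\lambda\}$. Put
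\[
\vol(v)=\lim_{\lambda\to\infty}\frac{\dim R/\fa_\lambda(v)}{\lambda^n/n!},\qquad \hvol(v)=A_X(v)^n\vol(v),\qquad \hvol(x,X)=\inf_v\hvol(v).
\]
Here $A_X(v)$ is the log discrepancy, which we always assume to be finite.

We call $X$ a \emph{cone} if it comes with a grading $R=\bigoplus_{\lambda\in\bR_{\ge0}}R_\lambda$ such that $R_0=\bC$. We then embed $X$ by homogeneous generators $z_i$ of weights $w_i>0$, and set
\[
\delta_\zeta(z)=(e^{w_i\zeta/2}z_i)_i,\qquad \zeta\in\bC.
\]
The closure $T$ of $\{\delta_\zeta;\ {\rm Re}\,\zeta=0\}$ is a compact torus whose weight spaces are the $R_\lambda$. The grading defines a valuation $\wt$ centered at the vertex $o$. With $A=A_X(\wt)$ we have $\delta_\zeta^*\mu=e^{A\,{\rm Re}\,\zeta}\mu$ (see \cite{LX18}).

A \emph{potential} on a cone is a psh function $\rho$, finite and continuous on $X\setminus\{o\}$, with $\rho\circ\delta_\zeta=\rho+{\rm Re}\,\zeta$. An example is $\max_iw_i^{-1}\log|z_i|^2$. A potential is \emph{Ricci-flat} if it is smooth on $X_{\rm reg}\setminus\{o\}$ and $(dd^ce^{A\rho/n})^n$ is a positive constant multiple of $\mu$ there.

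A valuation $v\in\Val_{X,x}$ is \emph{K-semistable} if it is quasi-monomial, $\gr_vR$ is finitely generated, and $\Spec\gr_vR$ is a K-semistable Fano cone. On the cone over a $\bQ$-Fano variety $V$, the valuation $\ord_V$ is K-semistable if and only if $V$ is. We say that $(X,x)$ \emph{degenerates} to a cone $X_0$ if $X_0\cong\Spec\gr_wR$ as varieties, for some divisorial valuation $w\in\Val_{X,x}$ with integer values. We use the following known results.

\begin{thm}\label{thm-known}
\begin{enumerate}
\item {\rm(\cite{Blu18, LX18, Xu20, XZ25})} The function $\hvol$ has a minimizer on $\Val_{X,x}$, and $v$ is a minimizer if and only if it is K-semistable. In this case $(X,x)$ degenerates to the cone $\Spec\gr_vR$, on which $\hvol(\wt)=\hvol(v)$.
\item {\rm(\cite{LWX21})} A K-semistable cone degenerates to a K-polystable cone with the same $\hvol(\wt)$.
\item {\rm(\cite{CS19}, \cite[Theorem 2.9]{Li21})} A K-polystable cone has a Ricci-flat potential.
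\item {\rm(\cite{dFEM04, LiuX19})} We have $\hvol(x,X)\le n^n$, with equality exactly at smooth points.
\end{enumerate}
\end{thm}

In item 1, $w$ is a multiple of a rational perturbation of $v$, which has the same graded ring \cite{LX18}. In item 2, $w$ comes from the special test configuration of \cite{LWX21}, twisted by a large integral vector of the Reeb cone. In item 3, the potential has the same unit ball as a bounded weighted soliton on a quasi-regular quotient. That soliton is a metric on an ample $\bQ$-line bundle whose Monge-Amp\`ere measure has an $L^p$ density with $p>1$. It is therefore continuous \cite{EGZ09, CGZ13}, and so is the potential.

\subsection{Capacity and energy}\label{sec-cap}

For a compact subset $K$ of an open set $\Omega\Subset X$, define the capacity and the modulus by
\[
\Capa(K,\Omega)=\sup\Big\{\int_K(dd^cu)^n;\ u\text{ psh on }\Omega,\ -1\le u\le0\Big\},\qquad \Mod(K,\Omega)=\Capa(K,\Omega)^{-1/n}.
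\]
The modulus increases with $\Omega$.

A \emph{ball} is a set $B=\{\rho<0\}$, where either $\rho=\log|z-x|^2-c$ in some affine embedding (a \emph{round} ball), or $X$ is a cone and $\rho$ is a potential. Let $\cT(B)$ be the set of bounded psh functions $u$ on $B$ with $q\rho\le u\le0$ for some $q>0$. Such a function extends to a psh function on $X$, equal to $q\rho$ outside $B$. For functions in $\cT(B)$ put
\[
\langle u_0,\dots,u_n\rangle=\int_B(-u_0)\,dd^cu_1\wedge\dots\wedge dd^cu_n,\qquad I(u)=\langle u,\dots,u\rangle .
\]

We relate these integrals to a compact manifold. Let $Y$ be a resolution of the projective closure of $X$, and let $H$ be the pull-back of $\cO(1)$. Then
\[
H_k:=H^0(Y,kH)=\{f\in R;\ |f|=O((1+|z|)^k)\},
\]
and psh metrics on $H$ correspond to psh functions $\phi\le\log(1+|z|^2)+O(1)$ on $X$. The energy of bounded psh metrics is determined by
\[
\cE(\phi)-\cE(\phi')=\frac1{n+1}\sum_{j=0}^n\int_Y(\phi-\phi')(dd^c\phi)^j\wedge(dd^c\phi')^{n-j}.
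\]
Fix $\ep_0>0$ such that $\ep_0\rho$ is a psh metric on $H$. Let $u\in\cT(B)$ satisfy $u\ge\ep_0\rho$, and set $u=0$ outside $B$. Let $\phi_u$ be the upper semicontinuous regularization of $\sup\{\phi;\ \phi\le u\text{ on }\bar B\}$. In particular $\phi_0=0$ on $B$.

Suppose that $\phi\le0$ on $\bar B$ and $c>0$. The function equal to $u$ on $B$ and to $\max\{\phi-c,\ep_0\rho\}$ elsewhere is psh, since $\phi-c<\ep_0\rho$ near $\partial B$. It is a competitor for $\phi_u$. Hence $\phi_u=\phi_0+u$ outside a pluripolar set, and
\begin{equation}\label{eq-EI}
\cE(\phi_0)-\cE(\phi_u)=\frac{I(u)}{n+1}.
\end{equation}
In the same way,
\[
\langle u_0,\dots,u_n\rangle=-\int_Y(\phi_{u_0}-\phi_0)\,dd^c(\phi_{u_1}-\phi_0)\wedge dd^c\phi_{u_2}\wedge\dots\wedge dd^c\phi_{u_n}.
\]
After rescaling, the standard properties of bounded psh metrics \cite{BBo10, BEGZ10} give the following facts on all of $\cT(B)$.
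\begin{itemize}
\item[(E1)] The form $\langle\cdot,\dots,\cdot\rangle$ is symmetric and satisfies the Cauchy-Schwarz inequality in any two variables.
\item[(E2)] If $u\le u'$, then $I(u)-I(u')\ge(n+1)\int_B(u'-u)(dd^cu')^n$.
\item[(E3)] If $u\le u'$, then $\int_B(dd^cu')^n\le\int_B(dd^cu)^n<\infty$. (Use the symmetry with $u_0=\max\{j\rho,-1\}$ and let $j\to\infty$.)
\item[(E4)] If $u_j$ increases to $u$ almost everywhere, then $I(u_j)\to I(u)$.
\end{itemize}

For a compact set $K\subset B$, let $h_K\in\cT(B)$ be the regularized supremum of the psh functions $u\le0$ with $u\le-1$ on $K$. By \cite{BT82, Bed82}, $h_K=-1$ on $K$ outside a pluripolar set, and $(dd^ch_K)^n$ is carried by $K$ and has mass $\Capa(K,B)$. Thus $I(h_K)=\Capa(K,B)$.

\begin{lem}\label{lem-cont}
Suppose that $\kappa>0$ and $0<\theta\le t<\kappa\,\Mod(K,B)$. Then there is a continuous $u\in\cT(B)$ with $u\ge-t$ on $B$, $u=-t$ on $K$, and $I(\max\{u,-\theta\})\le\kappa^n\theta$.
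\end{lem}
\begin{proof}
Choose $q$ with $q\rho\le-1$ on $K$. Let $g\ge\max\{q\rho,-1\}$ be a competitor for $h_K$, extended to $X$ by $q\rho$. By \cite{FN80} it is a decreasing limit of continuous psh functions $g_j$. Given $c>0$, for large $j$ we have $g_j<c$ on $\bar B$ and $g_j<c-1$ on $K$. Then $\max\{g_j-c,q\rho,-1\}$ is a continuous competitor which is at least $g-c$.

So $th_K$ is almost everywhere the increasing limit of continuous functions $u_j\in\cT(B)$ with $u_j\ge-t$ and $u_j|_K=-t$. By (E4) and (E3),
\[
\lim_jI(\max\{u_j,-\theta\})=I(\max\{th_K,-\theta\})\le\theta t^n\Capa(K,B)<\kappa^n\theta.\qedhere
\]
\end{proof}

\subsection{$L^2$ extension and Bergman kernels}

Let $\tau:\cX\to\bC$ be a flat family of normal affine varieties. Suppose it has a relative pluricanonical form that vanishes nowhere on the smooth locus of $\tau$, and let $\mu_\tau$ be the induced measures on the fibres.

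\begin{thm}[\cite{Blo13, GZ15}]\label{thm-OT}
Let $\cD\subset\{|\tau|<r\}$ be a Stein open subset of $\cX$, and let $\varphi$ be psh on $\cD$. Every holomorphic function $f$ on $\cD_0$ for which the right side below is finite has a holomorphic extension $F$ to $\cD$ with
\[
\frac1{\pi r^2}\int_{|\tau|<r}\Big(\int_{\cD_\tau}|F|^2e^{-\varphi}d\mu_\tau\Big)d{\rm Leb}(\tau)\le\int_{\cD_0}|f|^2e^{-\varphi}d\mu_0 .
\]
\end{thm}

The cited theorem concerns top degree forms on Stein manifolds. To apply it, remove a principal divisor not containing $\cX_0$, outside which $\tau$ is smooth and the relative canonical bundle has a generator $\omega$. There $\mu_\tau=e^{-\psi}|\omega|^2$ with $\psi$ pluriharmonic, and we use the weight $\varphi+\psi$. The resulting $F$ is locally $L^2$ on the smooth locus of $\tau$. It extends to $\cD$ because $\cX$ is normal.

Now let $D$ be a ball or $X$ itself, and let $u$ be a locally bounded psh function on $D$. Let $M>0$ satisfy $\int_De^{-Mu_+}d\mu<\infty$. For $p\in D$ and $s\in\bR$ put
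\begin{equation}\label{eq-b}
b(p,s)=\sup\Big\{|f(p)|^2;\ f\in\cO(D),\ \int_D|f|^2e^{-M(u-s)_+}d\mu\le1\Big\}.
\end{equation}
This is positive. It is finite because, on a normal space, $L^2$ convergence of holomorphic functions implies locally uniform convergence. The next lemma is Berndtsson's theorem \cite{Ber06}, with the proof of \cite{GZ15}.

\begin{lem}\label{lem-convex}
The function $s\mapsto\log b(p,s)$ is convex.
\end{lem}
\begin{proof}
Let $f$ have norm at most $1$ at $s$. Extend it by Theorem \ref{thm-OT} to $F$ on $D\times\{|\zeta-s|<r\}$, with the weight $M(u-{\rm Re}\,\zeta)_+$. Write ${\rm Av}$ for the average over this disc. By Jensen's inequality,
\[
\log|f(p)|^2\le{\rm Av}\log|F(p,\zeta)|^2\le{\rm Av}\log b(p,{\rm Re}\,\zeta)+\log{\rm Av}\|F(\cdot,\zeta)\|^2\le{\rm Av}\log b(p,{\rm Re}\,\zeta).
\]
So the Lipschitz function $\log b(p,{\rm Re}\,\zeta)$ is subharmonic.
\end{proof}

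\section{Statement of Main Results}

Let $x\in X$ be a closed point, and let $\Omega\Subset X$ be an open neighborhood of $x$.

\begin{defn}
A compact set $K$ is \emph{$\ep$-centered at $x$} if $|z-x|\le\mu(K)^\ep$ for all $z\in K$.
\end{defn}

For valuations the corresponding condition is $v(\mathfrak m_x)\ge2\ep A_X(v)$. Every valuation centered at $x$ satisfies it for some $\ep>0$. Our main theorem is the following.

\begin{thm}\label{main}
Let $x\in X$ be any klt singularity, let $v\in\Val_{X,x}$, and put $\kappa=\hvol(v)^{1/n}$. Consider the inequality
\begin{equation}\label{eq-VC}
\mu(K)\le C\,e^{-\kappa\,\Mod(K,\Omega)}.
\end{equation}
The following two conditions are equivalent:
\begin{enumerate}
\item $v$ is K-semistable;
\item for every $\ep>0$ there is a $C$ such that \eqref{eq-VC} holds for all compact $K\subset\Omega$ that are $\ep$-centered at $x$.
\end{enumerate}
If $X$ is a cone with vertex $x$, or if $X$ is smooth along $\bar\Omega\setminus\{x\}$, they are also equivalent to:
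\begin{enumerate}
\item[3.] there is a $C$ such that \eqref{eq-VC} holds for all compact $K\subset\Omega$.
\end{enumerate}
For K-semistable $v$ the inequality is optimal up to the value of $C$. That is, there are $\ep,c>0$ and $\ep$-centered compact sets $K_t$ with $0<\mu(K_t)\to0$ and $\mu(K_t)\ge ce^{-\kappa\,\Mod(K_t,\Omega)}$.
\end{thm}

The theorem rests on an estimate that holds at every klt point and for every compact set.

\begin{thm}\label{thm-local}
Put $\kappa=\hvol(x,X)^{1/n}$. There are $c,C>0$ such that
\[
\mu\big(K\cap\{|z-x|\le ce^{-\theta}\}\big)\le\exp\Big(-t+C\,\frac t\theta\Big)
\]
whenever $K\subset\Omega$ is compact and $0<\theta\le t\le\kappa\,\Mod(K,\Omega)$.
\end{thm}

Taking $\theta$ large and fixed gives the subcritical inequalities near $x$. Taking $\theta$ proportional to $t$ gives the critical one.

\begin{thm}\label{thm-MT}
Let $B$ be a ball containing $x$. Suppose that $X$ is a cone with vertex $x$, or that $X$ is smooth along $\bar B\setminus\{x\}$. For $\kappa>0$, we have
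\begin{equation}\label{eq-MT}
\sup\Big\{\int_B\exp\big(\kappa|u|^{\frac{n+1}n}\big)d\mu;\ u\in\cT(B)\text{ continuous},\ I(u)\le1\Big\}<\infty
\end{equation}
if and only if $\kappa^n\le\hvol(x,X)$.
\end{thm}

Let $\kappa^n=\hvol(x,X)$ and $\gamma=\frac{n+1}n\kappa$. Young's inequality gives $\gamma|u|\le\kappa|u|^{\frac{n+1}n}I(u)^{-\frac1n}+\frac{\gamma}{n+1}I(u)$. So Theorem \ref{thm-MT} implies
\[
\log\int_Be^{-\gamma u}d\mu\le\frac{\gamma}{n+1}I(u)+C .
\]
This is the inequality $(MT_\gamma)$ of \cite{GT23}, with zero boundary values, at the critical value of $\gamma$. In the setting of \cite{Li17} we have $\hvol(\ord_V)=r^nL^{n-1}$, and our results read as follows.

\begin{cor}
Let $V$ be a $\bQ$-Fano variety of dimension $n-1$, let $L=-r^{-1}K_V$ be Cartier, and let $B$ be a ball around the vertex $o$ of $X=C(V,L)$. Then \eqref{eq-VC} for all compact $K\subset B$, and \eqref{eq-MT}, both hold with $\kappa^n=\hvol(o,X)$. Each of them holds with $\kappa^n=r^nL^{n-1}$ if and only if $V$ is K-semistable.
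\end{cor}

\begin{examp}
Let $X=\{z_1^2+z_2^2+z_3^2+z_4^k=0\}$ with $k\ge5$. Then $\hvol(0,X)=27/2$, and the minimizer degenerates $X$ to $(\bC^2/\bZ_2)\times\bC$ (see \cite{LL19, LX20}). Theorem \ref{main} gives $\mu(K)\le C\exp(-3\,(2\Capa(K,\Omega))^{-1/3})$ for all compact $K\subset\Omega$. On the limit cone the extremal sets can be translated along $\bC$. So we cannot assume that a nearly extremal set contains $x$.
\end{examp}

\begin{rem}
We expect \eqref{eq-VC} to hold for all compact $K\subset\Omega$ on every klt variety, with $\kappa^n=\min_{p\in\bar\Omega}\hvol(p,X)$. We do not prove this. The constants in Theorem \ref{thm-local} depend on $x$ through a degeneration, and we have not controlled them as $x$ moves in a singular locus of positive dimension.
\end{rem}

Section \ref{sec-forward} contains the proof of the inequalities. We treat Ricci-flat cones first. We then go back along the two degenerations of Theorem \ref{thm-known}. At each step we obtain a holomorphic function that equals $1$ at $x$ and has small weighted $L^2$ norm. On a cone this is enough, because we can make $K$ invariant and average the function. In general we use the function to bound a Bergman kernel from below on $K$. Section \ref{sec-converse} proves the converse and the optimality, and Section \ref{sec-MT} proves Theorem \ref{thm-MT}.

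\section{K-semistability implies the critical inequality}\label{sec-forward}

We say that \emph{$X$ satisfies $({\rm VC}_\kappa)$} if for every $\Omega\Subset X$ there is a $C$ such that \eqref{eq-VC} holds for all compact $K\subset\Omega$. This property does not refer to a grading. Since the modulus increases with $\Omega$, it is enough to check it on a family of balls that exhausts $X$.

\subsection{A determinant formula for the capacity}

For norms $P\le Q$ on a complex vector space $E$ of finite dimension $d$, put
\[
\Lambda(E;P,Q)=\log\frac{{\rm Leb}\{P\le1\}}{{\rm Leb}\{Q\le1\}}.
\]

\begin{lem}\label{lem-lin}
The following hold up to an error $O(d\log(2d))$, with an absolute constant.
\begin{enumerate}
\item If $E$ is filtered, then $\Lambda(E;P,Q)$ is the sum of the same quantities for the graded pieces with their quotient norms.
\item If $P'\le Q'$ are norms on a subspace $E'$ and $Q'/P'\le Q/P$ there, then $\Lambda(E';P',Q')\le\Lambda(E;P,Q)$.
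\item If for each $i=1,\dots,d$ we have $Q^2\le e^{a_i}P^2$ on a subspace of codimension less than $i$, then $\Lambda(E;P,Q)\le\sum_ia_i$.
\end{enumerate}
\end{lem}
\begin{proof}
By John's theorem each norm is within a factor $\sqrt{2d}$ of a Hermitian norm. The induced norms on subquotients are then within the same factor. For Hermitian norms, $\Lambda$ is the sum of the logarithms of the eigenvalues of $Q^2$ relative to $P^2$. Item 1 is then exact by Gram-Schmidt, and items 2 and 3 follow from the min-max principle.
\end{proof}

If $P$ and $Q$ are invariant under a compact torus, the projections to the weight spaces do not increase them. Item 1 then splits $\Lambda$ as a sum over the weight spaces with the restricted norms.

Fix a ball $B$. For a norm $Q\ge\|\cdot\|_B$ on $R$ and positive integers $q,k$, put
\[
\Lambda_{q,k}(Q)=\frac{(n+1)!}{k^{n+1}}\,\Lambda(H_{qk};\|\cdot\|_B,Q).
\]
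Since $\dim H_{qk}=O(k^n)$, the errors in Lemma \ref{lem-lin} disappear from $\Lambda_{q,k}$ as $k\to\infty$. For $u\in\cT(B)$ write $\|f\|_{ku}=\sup_B|f|e^{-ku/2}$.

\begin{prop}\label{prop-det}
Let $u\in\cT(B)$ be continuous, let $K\subset B$ be compact, and let $a>0$. For every sufficiently large $q$,
\[
\lim_{k\to\infty}\Lambda_{q,k}(\|\cdot\|_{ku})=I(u),\qquad
\lim_{k\to\infty}\Lambda_{q,k}\big(\max\{\|\cdot\|_B,e^{ka/2}\|\cdot\|_K\}\big)=a^{n+1}\Capa(K,B).
\]
\end{prop}
\begin{proof}
We use \cite[Theorem A]{BBo10} for the big line bundle $H$ on $Y$. For $i=1,2$, let $\psi_i$ be a continuous function on a non-pluripolar compact set $E_i\subset X$. Let $\phi^{(i)}$ be the regularized supremum of the psh metrics that are at most $\psi_i$ on $E_i$. The theorem says that
\[
\lim_{k\to\infty}\frac{n!}{k^{n+1}}\log\frac{{\rm Leb}\{f\in H_k;\ |f|^2\le e^{k\psi_1}\text{ on }E_1\}}{{\rm Leb}\{f\in H_k;\ |f|^2\le e^{k\psi_2}\text{ on }E_2\}}=\cE(\phi^{(1)})-\cE(\phi^{(2)}).
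\]
Take $(E_1,\psi_1)=(\bar B,0)$ and $(E_2,\psi_2)=(\bar B,u/q)$, where $u/q\ge\ep_0\rho$. The first formula follows from \eqref{eq-EI} and $q^{n+1}I(u/q)=I(u)$.

For the second, take $E_2=\partial B\cup K$, with $\psi_2=0$ on $\partial B$ and $\psi_2=-a/q$ on $K$. The maximum principle and the gluing before \eqref{eq-EI} give $\phi^{(2)}=\phi_0+ah_K/q$ outside a pluripolar set. We conclude in the same way, since $I(ah_K)=a^{n+1}\Capa(K,B)$.
\end{proof}

We now pass to leading terms. Suppose that a real valuation on $R$ has as graded ring the coordinate ring of a cone $X_0$, with the same grading up to sign. Write $\bin(f)$ for the leading term of $f$. Let $B_0\subset X_0$ be a ball invariant under the torus of $X_0$. Assume:
\begin{itemize}
\item[(L)] For every $q_0$ there is a $q$ such that, for all $k$, each nonzero homogeneous $g\in H_{q_0k}(X_0)$ equals $\bin(f)$ for some $f\in H_{qk}(X)$ with $\|f\|_B\le\|g\|_{B_0}$.
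\end{itemize}

\begin{prop}\label{prop-lead}
Let $Q_k\ge\|\cdot\|_B$ be norms on $R$, let $a>0$, and let $K_0\subset B_0$ be an invariant compact set. Suppose that $e^{ka/2}\|\bin(f)\|_{K_0}\le Q_k(f)$ for all $f$ and $k$. Then for all large $q$,
\[
a^{n+1}\Capa(K_0,B_0)\le\liminf_{k\to\infty}\Lambda_{q,k}(Q_k).
\]
\end{prop}
\begin{proof}
Choose $q_0$ so that Proposition \ref{prop-det} applies to $K_0\subset B_0$, and take $q$ as in (L). Let $E$ be a graded piece of $H_{qk}(X)$, with the quotient norms $P$ and $Q$ of $\|\cdot\|_B$ and $Q_k$. Let $E'$ be the piece of $H_{q_0k}(X_0)$ of the same degree, with the norms
\[
P'=\|\cdot\|_{B_0},\qquad Q'=\max\{P',e^{ka/2}\|\cdot\|_{K_0}\}.
\]
By (L), $E'\subset E$ and $P'\ge P$. By hypothesis, $Q'\le\max\{P',Q\}$. Hence $Q'/P'\le Q/P$. Apply item 2 of Lemma \ref{lem-lin}, and sum over the degrees using item 1 on both sides. Proposition \ref{prop-det} on $X_0$ finishes the proof.
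\end{proof}

\subsection{Reduction to invariant sets on a cone}

In this subsection and the next, $X$ is a cone, $\rho$ is a potential and $B=\{\rho<0\}$.

\begin{lem}\label{lem-W}
Let $u$ be psh on $X$ with $u-\rho_+$ bounded, and let $M>A$. Suppose that $u$ is $T$-invariant, or that $M\le A+\min_iw_i$. Then $W(s)=\int_Xe^{-M(u-s)_+}d\mu$ is log-concave.
\end{lem}
\begin{proof}
By Lemma \ref{lem-convex} it suffices to show that $b(o,s)=1/W(s)$. In the first case, averaging over $T$ replaces $f$ by the constant $f(o)$ and does not increase the norm. In the second case, the homogeneous components of a function of finite norm lie in $L^2(e^{-M\rho_+}\mu)$. A nonzero element of $R_\lambda$ lies in this space only if $\lambda+A<M$. So only the constants have finite norm.
\end{proof}

\begin{prop}\label{prop-sym}
For every compact $K\subset B$ there is a $T$-invariant compact set $K^\circ\subset B$ with $\mu(K^\circ)\ge\mu(K)$ and $\Capa(K^\circ,B)\le\Capa(K,B)$.
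\end{prop}
\begin{proof}
We may assume $\mu(K)>0$. Let $c=\max_K\rho$, and let $f^{\rm top}$ be the homogeneous component of $f\in R$ of highest degree. Define
\[
K^\circ=\{z;\ \rho(z)\le c\ \text{ and }\ |f^{\rm top}(z)|\le\|f\|_K\text{ for all }f\in R\}.
\]
Apply Proposition \ref{prop-lead} with $X_0=X$, $B_0=B$, $\bin(f)=f^{\rm top}$, $a=1$ and $Q_k=\max\{\|\cdot\|_B,e^{k/2}\|\cdot\|_K\}$. Condition (L) holds with $f=g$. Together with Proposition \ref{prop-det}, this gives the inequality of capacities.

For the volumes, take finitely many $f_i\in R$ of top degrees $d_i>0$ with $\|f_i\|_K=1$, and put
\[
u=\max_i\{0,\ \rho-c,\ d_i^{-1}\log|f_i|^2\},\qquad \hat u=\max_i\{\rho-c,\ d_i^{-1}\log|f_i^{\rm top}|^2\}.
\]
Then $u=0$ on $K$ and $u-\rho_+$ is bounded. As $s\to+\infty$, the functions $u\circ\delta_s-s\ge\rho-c$ converge pointwise to $\hat u$ away from $o$. Take $M=A+\min_iw_i$. By dominated convergence and the homogeneity of $\hat u$,
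\[
\lim_{s\to+\infty}e^{-As}W(s)=\int_Xe^{-M\hat u_+}d\mu=\frac M{M-A}\,\mu\{\hat u\le0\}.
\]
The function $\log W(s)-As$ is concave by Lemma \ref{lem-W} and has a finite limit, so it is nondecreasing. The right derivative of $W$ at $0$ is $M(W(0)-\mu\{u=0\})$, and it must be at least $AW(0)$. Therefore
\[
\mu(K)\le\mu\{u=0\}\le\frac{M-A}M\,W(0)\le\mu\{\hat u\le0\}.
\]
Finally, $K^\circ$ is the intersection of a decreasing sequence of compact sets of the form $\{\hat u\le0\}$.
\end{proof}

\subsection{Case of Ricci-flat cones}

\begin{prop}\label{prop-RF}
Let $\rho$ be Ricci-flat and $\kappa=\hvol(\wt)^{1/n}$. Then $\mu(K)\le\mu(B)e^{-\kappa\,\Mod(K,B)}$ for every compact $K\subset B$. In particular $X$ satisfies $({\rm VC}_\kappa)$.
\end{prop}
\begin{proof}
Identify $X\setminus\{o\}$ with $\bR\times\{\rho=0\}$ by $(s,y)\mapsto\delta_sy$. Then $\mu=A\mu(B)e^{As}\,ds\,d\eta$ for a probability measure $\eta$. On $X_{\rm reg}\setminus\{o\}$ we have $(dd^c\rho)^n=0$. So the Ricci-flat equation says that $d\rho\wedge d^c\rho\wedge(dd^c\rho)^{n-1}$ is a multiple of $ds\,d\eta$. Hence, for a constant $m_0>0$,
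\[
(dd^c\max\{\rho,s\})^n=m_0\,(\delta_s)_*\eta .
\]
To find $m_0$, take $u=\max\{\rho,-1\}$. On $R_\lambda$ we have $\|f\|^2_{ku}=e^{(k-\lambda)_+}\|f\|_B^2$. Proposition \ref{prop-det} gives
\[
m_0=I(u)=\lim_{k\to\infty}\frac{(n+1)!}{k^{n+1}}\sum_\lambda(k-\lambda)_+\dim R_\lambda=\vol(\wt).
\]

By Proposition \ref{prop-sym} we may assume that $K$ is invariant and $\mu(K)>0$. Then $h=h_K$ is invariant and $q\rho\le h<0$ for some $q$. For each $y$, the function $s\mapsto h(\delta_sy)$ is convex on $(-\infty,0]$ and vanishes at $0$. Let $\ell(y)\in(0,q]$ be its left derivative at $0$. Since $h(\delta_sy)\ge\ell(y)s$,
\[
\mu\{h\le-\ep\}\le\mu(B)\int e^{-A\ep/\ell}\,d\eta .
\]
Apply Lemma \ref{lem-W} to $h/q$, extended by $\rho$, and let $M\to\infty$. This shows that $\mu\{h\le s\}$ is log-concave on $[-1,0]$. Thus for $0<\ep<1$,
\[
\log\frac{\mu(K)}{\mu(B)}\le\frac1\ep\log\frac{\mu\{h\le-\ep\}}{\mu(B)}\le-\int\frac{1-e^{-A\ep/\ell}}\ep\,d\eta .
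\]
Let $\ep\to0$ and use Jensen's inequality. We get
\begin{equation}\label{eq-slope}
\log\frac{\mu(B)}{\mu(K)}\ge A\int\frac{d\eta}\ell\ge\frac A{\int\ell\,d\eta}.
\end{equation}

We bound $\int\ell\,d\eta$ by a mixed inequality as in \cite{Ceg04}. Let $a_j$ be the value of $\langle\cdot,\dots,\cdot\rangle$ on $j$ copies of $h$ and $n+1-j$ copies of $\max\{\rho,-\ep\}$. Then
\[
a_0=\ep m_0,\qquad a_1=m_0\int-h(\delta_{-\ep}y)\,d\eta,\qquad a_n\le\ep\,\Capa(K,B).
\]
By (E1) the sequence $a_j$ is log-convex, so $(a_1/a_0)^n\le a_n/a_0$. As $\ep\to0$ this becomes $(\int\ell\,d\eta)^n\le\Capa(K,B)/m_0$. Insert this in \eqref{eq-slope} and use $\kappa^n=A^nm_0$. The last assertion follows because $\rho-c$ is Ricci-flat for every constant $c$.
\end{proof}

\subsection{Peak functions and the case of arbitrary cones}\label{sec-peak}

Suppose that $(X,x)$ degenerates to $X_0=\Spec\gr_wR$. Choose generators $z_i\in\mathfrak m_x$ of $R$ whose initial terms $y_i=\bin(z_i)$ generate $\gr_wR$, and put $w_i=w(z_i)$. Embed $X$ by the $z_i$ and $X_0$ by the $y_i$, and let $B=X\cap\{|z|<1\}$. By rescaling the $z_i$ we can make $B$ contain any given compact set.

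The ideal $\fa_j(w)$ is generated by the monomials of weight at least $j$. Indeed, this is true modulo $\fa_l(w)$ for every $l$, and $\fa_l(w)\subset\mathfrak m_x^j$ for large $l$ by Izumi's inequality. So
\[
\cX=\Spec\bigoplus_{j\in\bZ}\fa_j(w)\tau^{-j}
\]
is a flat family of normal varieties over $\bC$. Its central fibre is $X_0$, and $\cX\setminus X_0=X\times\bC^*$. The projection extends to a morphism $\pi:\cX\to X$ with $\pi(X_0)=\{x\}$. For $f\in R\setminus\{0\}$, the regular function $\tilde f=\tau^{-w(f)}\pi^*f$ restricts to $\bin(f)$ on $X_0$.

Since $X_0$ is reduced and irreducible, there is an integer $e$ such that the relative form $\tau^{e}\sigma$ has neither a zero nor a pole along $X_0$. It induces $\mu_\tau=|\tau|^{2e/m}\mu$ for $\tau\ne0$. On $X_0$ it induces the canonical measure $\mu_0$, which on a cone is unique up to a constant factor.

\begin{prop}\label{prop-peak}
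Suppose that $X_0$ satisfies $({\rm VC}_\kappa)$. Then there is a constant $C$ with the following property. If $t>0$ and $u\in\cT(B)$ is continuous, with $u\ge-t$ and $I(u)\le\kappa^nt$, then there is $f\in\cO(B)$ with
\[
f(x)=1,\qquad\int_B|f|^2e^{-3(u+t)}d\mu\le Ce^{-t}.
\]
\end{prop}
\begin{proof}
All constants below are independent of $u$ and $t$. We grade $X_0$ by $w$, and denote by $\Delta$ the closed unit polydisc of $\bC^N$.

\emph{Step 1: a ball that satisfies {\rm(L)}.} The restriction $\cO(\bC^N)\to\cO(X_0)$ of holomorphic functions is surjective, hence open. So there are a compact set $E\subset X_0$ and a constant $C_0\ge1$ such that every $g$ has an extension $G$ with $\|G\|_\Delta\le C_0\|g\|_E$. Let $B_0\subset X_0$ be a round ball centered at $o$ that contains $X_0\cap\Delta$ and $\delta_sE$, where $e^{s/2}=C_0$.

Let $g\ne0$ be homogeneous of degree $j\ge1$. Averaging over the circle, we may take $G$ to be a polynomial of weight $j$. Then $f=G|_X$ lies in $H_j(X)$, and
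\[
\bin(f)=g,\qquad \|f\|_B\le C_0\|g\|_E\le\|g\|_{B_0}.
\]
If $g\in H_{q_0k}(X_0)$, then $j\le q_0k\max_iw_i$. Constants lift to themselves. This proves (L).

\emph{Step 2: the degeneration of $u$.} Let $\cS$ be the set of pairs $(f,k)$ with $f\in R\setminus\{0\}$, $k\ge1$ and $|f|^2\le e^{ku}$ on $B$. Define a lower semicontinuous function on $X_0$ by
\[
u_0=\sup_{(f,k)\in\cS}\frac1k\log|\bin(f)|^2 .
\]
The pairs $(e^{-t/2}z_i^l,1)$ belong to $\cS$ for all $l\ge0$. Hence $u_0\ge-t$, and $u_0=+\infty$ outside $\Delta$. For $0<a\le t$, the set $K_a=\{u_0\le-a\}$ is compact and invariant. Propositions \ref{prop-lead} and \ref{prop-det}, with $Q_k=\|\cdot\|_{ku}$, give
\[
a^{n+1}\Capa(K_a,B_0)\le I(u)\le\kappa^nt .
\]
By the convexity of $a\mapsto a^{1+1/n}$,
\[
\kappa\,\Mod(K_a,B_0)\ge a^{1+1/n}t^{-1/n}\ge t-(1+\tfrac1n)(t-a)\ge2a-t .
\]
So $({\rm VC}_\kappa)$ gives $\mu_0(K_a)\le Ce^{t-2a}$, and
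\[
\int_{X_0}e^{-3u_0}d\mu_0\le\mu_0(X_0\cap\Delta)+3\int_0^te^{3a}\mu_0(K_a)\,da\le C_1e^{2t}.
\]
The function $u_0$ is the supremum over a countable subset of $\cS$. The maximum over the pairs $(e^{-t/2}z_i^l,1)$ with $l\le l_0$ already gives a finite integral when $l_0$ is large. By dominated convergence there are finitely many $(f_i,k_i)\in\cS$ with
\begin{equation}\label{eq-central}
\int_{X_0}\exp\Big(-3\max_ik_i^{-1}\log|\bin(f_i)|^2\Big)d\mu_0\le2C_1e^{2t}.
\end{equation}

\emph{Step 3: extension from the central fibre.} The open set $\cD=\pi^{-1}(B)\cap\{|\tau|<2\}$ is Stein and contains $X_0$. On it consider the psh function
\[
U=\max_i\{u\circ\pi,\ k_i^{-1}\log|\tilde f_i|^2\}.
\]
Since $w(f_i)\ge0$, we have $U=u\circ\pi$ for $|\tau|\ge1$. By Theorem \ref{thm-OT} and \eqref{eq-central}, the constant $1$ on $X_0$ extends to $F\in\cO(\cD)$ with
\[
\int_{|\tau|<2}\int_{\cD_\tau}|F|^2e^{-3U}d\mu_\tau\,d{\rm Leb}(\tau)\le Ce^{2t}.
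\]
The circle acts on $\cX$ by rotating $\tau$ and fixing $\pi$. It preserves $\cD$, $U$ and the measure, so we may replace $F$ by its average. Then $F$ is independent of $\tau$ on $B\times\{0<|\tau|<2\}$. By continuity $F=f\circ\pi$ on $\cD$ for some $f\in\cO(B)$, and restriction to $X_0$ gives $f(x)=1$. Integrating over $1<|\tau|<2$ only, we get $\int_B|f|^2e^{-3u}d\mu\le Ce^{2t}$.
\end{proof}

\begin{cor}\label{cor-step}
Let $X$ be a cone. If $(X,o)$ degenerates to a cone that satisfies $({\rm VC}_\kappa)$, then $X$ satisfies $({\rm VC}_\kappa)$.
\end{cor}
\begin{proof}
Let $B'$ be the ball of a potential on $X$, and choose $B\supset B'$ as above. Let $K\subset B'$ be compact, and let $K^\circ\subset B'$ be given by Proposition \ref{prop-sym}. Take $0<t<\kappa\,\Mod(K,B')$, so that $t<\kappa\,\Mod(K^\circ,B)$. Lemma \ref{lem-cont} with $\theta=t$ and Proposition \ref{prop-peak} give $f\in\cO(B)$ with $f(o)=1$ and $\int_{K^\circ}|f|^2d\mu\le Ce^{-t}$. The $T$-average of $f$ on $B'$ is the constant $1$. Hence
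\[
\mu(K)\le\mu(K^\circ)\le\int_{K^\circ}|f|^2d\mu\le Ce^{-t}.\qedhere
\]
\end{proof}

\begin{cor}\label{cor-cone}
Let $\kappa=\hvol(x,X)^{1/n}$. Then $(X,x)$ degenerates to a cone that satisfies $({\rm VC}_\kappa)$. If $X$ is a cone with vertex $x$, then $X$ itself satisfies $({\rm VC}_\kappa)$.
\end{cor}
\begin{proof}
By Theorem \ref{thm-known}, $(X,x)$ degenerates to a cone $X_1$, which degenerates to a Ricci-flat cone $X_2$ with $\hvol(\wt)=\kappa^n$. Apply Proposition \ref{prop-RF} to $X_2$, and then Corollary \ref{cor-step} to $X_1$. If $X$ is a cone, apply Corollary \ref{cor-step} once more.
\end{proof}

\subsection{Proof of Theorem \ref{thm-local}}

Take the degeneration given by Corollary \ref{cor-cone}, with the embedding and the ball $B\supset\Omega$ of Section \ref{sec-peak}. Thus $x=0$. Changing the embedding only changes the constant $c$.

We need an extension operator. Holomorphic functions on $B$ extend to the unit ball of $\bC^N$. By the open mapping theorem, each $f\in\cO(B)\cap L^2(\mu)$ has an extension whose $L^2$ norm on $\{|z|<3/4\}$ is at most $C\|f\|_{L^2(B)}$. Let $f^\sharp$ be the extension to $\{|z|<3/4\}$ of least $L^2$ norm. It depends linearly on $f$, and
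\begin{equation}\label{eq-sharp}
\sup_{|z|\le1/2}|f^\sharp|\le C\|f\|_{L^2(B)} .
\end{equation}

By continuity in $(\theta,t)$ we may assume $t<\kappa\,\Mod(K,B)$. Let $u$ be given by Lemma \ref{lem-cont}. Define $b(p,s)$ by \eqref{eq-b} with $D=B$ and $M=3$. All constants below are independent of $K$, $t$ and $\theta$.

\emph{Step 1: the coarse scale.} Apply Proposition \ref{prop-peak} to $\max\{u,-\theta\}$, with $\theta$ in place of $t$. We get $f$ with
\[
f(0)=1,\qquad\int_B|f|^2e^{-3(u+\theta)_+}d\mu\le Ce^{-\theta}.
\]
Since $u\le0$, we have $\|f\|_{L^2(B)}\le Ce^{\theta}$. By \eqref{eq-sharp} and the Schwarz lemma, $|f(p)-1|\le Ce^\theta|p|$ for $p\in X$ with $|p|\le1/2$. So there is a constant $c\in(0,1/2]$ such that $|f(p)|\ge1/2$ for $|p|\le ce^{-\theta}$. For such $p$,
\[
\log b(p,-\theta)\ge\theta-C_2,\qquad\log b(p,0)\le C_2,
\]
with $C_2>0$. The second bound follows from \eqref{eq-sharp}, because the weight is trivial at $s=0$.

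\emph{Step 2: the scale of $K$.} By Lemma \ref{lem-convex}, for $|p|\le ce^{-\theta}$,
\begin{equation}\label{eq-lower}
\log b(p,-t)\ge\frac t\theta\log b(p,-\theta)-\Big(\frac t\theta-1\Big)\log b(p,0)\ge t-2C_2\frac t\theta .
\end{equation}

\emph{Step 3: the integral of the kernel.} Let $\cH$ be the Hilbert space of holomorphic functions on $B$ with squared norm $\int_B|f|^2e^{-3(u+t)}d\mu$. Its Bergman kernel on the diagonal is $b(\cdot,-t)$. A unit vector $f\in\cH$ satisfies
\[
\int_K|f|^2d\mu\le1,\qquad\|f\|^2_{L^2(B)}\le e^{3t}.
\]
Put $l=\lceil3t/(2\theta)\rceil\le3t/\theta$. Let $\cH'$ be the closed subspace of those $f$ for which $f^\sharp$ vanishes to order at least $l$ at $0$. Its codimension is at most $l^N$. For a unit vector $f\in\cH'$ and $|p|\le ce^{-\theta}$, the Schwarz lemma gives
\[
|f(p)|^2\le Ce^{3t}(2|p|)^{2l}\le Ce^{3t-2l\theta}\le C .
\]
So the Bergman kernel of $\cH'$ is at most $C$ on $K'=K\cap\{|z|\le ce^{-\theta}\}$. The kernel of the orthogonal complement of $\cH'$ has integral at most $l^N$ over $K$. Since $t/\theta\ge1$,
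\[
\int_{K'}b(p,-t)\,d\mu(p)\le l^N+C\mu(B)\le e^{C_3t/\theta}.
\]
Together with \eqref{eq-lower} this gives $\mu(K')\le\exp(-t+(2C_2+C_3)t/\theta)$. \qed

\subsection{Centered sets and isolated singularities}

We now prove $(1)\Rightarrow(2)$ and $(1)\Rightarrow(3)$ in Theorem \ref{main}. Let $v$ be K-semistable, so that $\kappa^n=\hvol(x,X)$. We may assume $\mu(K)>0$.

\begin{proof}[Proof of $(1)\Rightarrow(2)$]
First apply Theorem \ref{thm-local} at each point of $\bar\Omega$, in a larger domain and with $\theta=2C$. Finitely many of the resulting neighborhoods cover $\bar\Omega$. This shows that $\mu(K)\to0$ uniformly as $\Mod(K,\Omega)\to\infty$. So it suffices to treat sets for which $s=-\log\mu(K)$ is large.

Let $K$ be $\ep$-centered, where we may assume $\ep\le1$. Let $c$ and $C$ be the constants of Theorem \ref{thm-local} at $x$. Put $\theta=\ep s/2$ and $t=s+1+4C/\ep$. For large $s$ we have $K\subset\{|z-x|\le ce^{-\theta}\}$ and $\theta\le t\le2s$. If $t\le\kappa\,\Mod(K,\Omega)$, Theorem \ref{thm-local} would give $-s\le-t+4C/\ep=-s-1$. Hence $\kappa\,\Mod(K,\Omega)<s+1+4C/\ep$, which is \eqref{eq-VC}.
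\end{proof}

\begin{proof}[Proof of $(1)\Rightarrow(3)$]
For cones this is Corollary \ref{cor-cone}. Suppose that $X$ is smooth along $\bar\Omega\setminus\{x\}$. For a set $J$ of $n$ indices, let $\pi_J:X\to\bC^n$ be the coordinate projection, and write $(dz_J)^{\otimes m}=g_J\sigma$ with $g_J\in R$. The $g_J$ have no common zero on $X_{\rm reg}$. By the Nullstellensatz at $x$, there are $c_1>0$ and $\beta\ge0$ with
\[
\max_J|g_J|^{2/m}\ge c_1|z-x|^\beta\quad\text{on }\bar\Omega .
\]
If $x$ is a smooth point we take $\beta=0$. For $d>0$, the compact sets $K_J=K\cap\{|g_J|^{2/m}\ge c_1d^\beta\}$ cover $K\cap\{|z-x|\ge d\}$.

On $\{g_J\ne0\}$ the map $\pi_J$ is a local biholomorphism with fibres of bounded cardinality. Hence $\mu(K_J)\le Cd^{-\beta}\,{\rm Leb}(\pi_JK_J)$. Pulling back psh functions also gives $\Capa(\pi_JK_J,B')\le\Capa(K,\Omega)$, where $B'\subset\bC^n$ is a ball containing $\pi_J(\Omega)$. Since $\bC^n$ is a Ricci-flat cone with $\hvol(\wt)=n^n$, Proposition \ref{prop-RF} yields
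\begin{equation}\label{eq-far}
\mu(K\cap\{|z-x|\ge d\})\le Cd^{-\beta}e^{-n\,\Mod(K,\Omega)} .
\end{equation}

If $x$ is smooth, then $\kappa=n$ and we let $d\to0$. Otherwise $\kappa<n$ by Theorem \ref{thm-known}, and we can fix $\ep\in(0,1]$ with $\beta\ep\le n/\kappa-1$. Put $t=\kappa\,\Mod(K,\Omega)$ and $d=ce^{-\ep t}$. By \eqref{eq-far}, the part of $K$ at distance at least $d$ from $x$ has measure at most $Ce^{-t}$. By Theorem \ref{thm-local} with $\theta=\ep t$, the rest has measure at most $e^{C/\ep}e^{-t}$.
\end{proof}

\section{The critical inequality implies K-semistability}\label{sec-converse}

The next proposition shows that quasi-monomial valuations are among the competitors in \eqref{eq-VC}.

\begin{prop}\label{prop-tube}
Let $v\in\Val_{X,x}$ be quasi-monomial. There are $\ep,c>0$ and, for all large $t$, compact sets $K_t\subset\Omega$ that are $\ep$-centered at $x$ and satisfy
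\[
c\,e^{-A_X(v)t}\le\mu(K_t)\le c^{-1}e^{-A_X(v)t},\qquad\Capa(K_t,\Omega)\le\frac{\vol(v)}{t^n}.
\]
\end{prop}
\begin{proof}
Let $B\subset\Omega$ be a round ball centered at $x$. Choose a log resolution $g:X'\to X$ on which $v$ is monomial, with weights $\alpha_1,\dots,\alpha_r>0$ along divisors $D_1,\dots,D_r$. Near a general point of the center of $v$, choose coordinates $y$ with $D_i=\{y_i=0\}$, such that $g$ maps the closed unit polydisc into $B$. Put $\alpha_i=0$ for $i>r$, and define
\[
K_t=g\big(\{y;\ |y_i|^2\le e^{-\alpha_it}\text{ for all }i\}\big).
\]
The density of $g^*\mu$ is comparable to $\prod_{i\le r}|y_i|^{2A_X(D_i)-2}$. This gives the bounds on $\mu(K_t)$.

For $f\in R\setminus\{0\}$ and $y$ in the polydisc, the function $\zeta\mapsto e^{-v(f)\zeta/2}(g^*f)((e^{\alpha_i\zeta/2}y_i)_i)$ is holomorphic and bounded on $\{{\rm Re}\,\zeta\le0\}$. By the Phragm\'en-Lindel\"of principle,
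\begin{equation}\label{eq-schwarz}
\|f\|^2_{K_t}\le e^{-v(f)t}\|f\|_B^2 .
\end{equation}
Applied to the components of $z-x$, this shows that $K_t$ is $\ep$-centered for a fixed $\ep$ and all large $t$.

Let $v_1\le v_2\le\cdots$ be the values of $v$ on $H_{qk}$, counted with multiplicity, and let $Q_k=\max\{\|\cdot\|_B,e^{k/2}\|\cdot\|_{K_t}\}$. By \eqref{eq-schwarz}, item 3 of Lemma \ref{lem-lin} applies with $a_i=(k-tv_i)_+$. Moreover
\[
\sum_i(k-tv_i)_+\le\int_0^k\dim\big(R/\fa_{a/t}(v)\big)\,da=\frac{\vol(v)}{t^n}\cdot\frac{k^{n+1}}{(n+1)!}+o(k^{n+1}).
\]
Proposition \ref{prop-det} now gives $\Capa(K_t,\Omega)\le\Capa(K_t,B)\le\vol(v)t^{-n}$.
\end{proof}

\begin{proof}[Completion of the proof of Theorem \ref{main}]
Clearly $(3)\Rightarrow(2)$. Assume (2). Let $v_*$ be a minimizer, which is quasi-monomial by Theorem \ref{thm-known}. Apply \eqref{eq-VC} to the sets $K_t$ attached to $v_*$:
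\[
c\,e^{-A_X(v_*)t}\le C\exp\big(-\kappa\,t\,\vol(v_*)^{-1/n}\big).
\]
Letting $t\to\infty$ gives $\hvol(v)=\kappa^n\le\hvol(v_*)$. So $v$ is a minimizer, and hence it is K-semistable.

Finally, if $v$ is K-semistable, its own sets $K_t$ satisfy $\kappa\,\Mod(K_t,\Omega)\ge A_X(v)t$. Thus $\mu(K_t)\ge ce^{-\kappa\,\Mod(K_t,\Omega)}$, which is the optimality statement.
\end{proof}

\section{Proof of Theorem \ref{thm-MT}}\label{sec-MT}

We reduce to one variable by rearranging $u$ with respect to the modulus.

\begin{lem}\label{lem-rearr}
Let $u\in\cT(B)$ be continuous, and put $K_s=\{u\le-s\}$ for $s>0$. There is a concave nondecreasing Lipschitz function $\chi$ on $[0,\infty)$ with $\chi(0)=0$ such that
\[
\int_0^\infty\chi'(r)^{n+1}dr\le I(u),\qquad\text{and}\qquad\chi(r)\ge s\ \text{ whenever }r\ge\Mod(K_s,B).
\]
\end{lem}
\begin{proof}
For $a\ge0$, let $u_a\in\cT(B)$ be the largest psh function below $\min\{0,u+a\}$. Put $\nu(a)=\int_B(dd^cu_a)^n$. By (E3), $\nu$ is nonincreasing, and it vanishes for large $a$.

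By balayage, $(dd^cu_a)^n$ is carried by the set where $u_a=\min\{0,u+a\}$. On each component of $B$, the function $u_a$ is either negative or identically zero. So this measure is carried by $\{u_a=u+a\}$. For $a<a'$, (E2) therefore gives
\[
I(u_a)-I(u_{a'})\ge(n+1)(a'-a)\,\nu(a').
\]
Summing over finer and finer partitions, we get $I(u)\ge(n+1)\int_0^\infty\nu(a)\,da$.

For $a<s$ we have $u_a\le(s-a)h_{K_s}$. By (E3), $\nu(a)\ge(s-a)^n\Capa(K_s,B)$. Hence
\[
\chi(r)=\inf_{a\ge0}\big(a+\nu(a)^{1/n}r\big)
\]
is at least $s$ when $r\ge\Mod(K_s,B)$. The function $\chi$ is concave, nondecreasing, bounded and Lipschitz, and $\chi(0)=0$.

For $y>0$, let $r_y$ be the length of $\{\chi'>y\}$, and put $a_y=\int_0^\infty(\chi'-y)_+dr=\chi(r_y)-yr_y$. If $0\le a<a_y$, the inequality $a+\nu(a)^{1/n}r_y\ge\chi(r_y)$ forces $\nu(a)>y^n$. Therefore
\[
\int_0^\infty\nu(a)\,da\ge\int_0^\infty a_y\,d(y^n)=\frac1{n+1}\int_0^\infty\chi'(r)^{n+1}dr.\qedhere
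\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-MT}]
Suppose that $\kappa^n\le\hvol(x,X)$ and $I(u)\le1$. By Theorem \ref{main} and Lemma \ref{lem-rearr}, for all $s>0$,
\[
\mu\{|u|\ge s\}\le Ce^{-\kappa\,\Mod(K_s,B)}\le C\int_{\{\chi\ge s\}}\kappa e^{-\kappa r}dr .
\]
Put $\varphi(r)=\kappa^{n/(n+1)}\chi(r/\kappa)$. Then $\varphi(0)=0$ and $\int_0^\infty\varphi'(r)^{n+1}dr\le1$, and the last display gives
\[
\int_B\exp\big(\kappa|u|^{\frac{n+1}n}\big)d\mu\le\mu(B)+C\int_0^\infty\exp\big(\varphi(r)^{\frac{n+1}n}-r\big)dr .
\]
Moser's lemma \cite{Mos71} says that, for nondecreasing $\varphi$ with these two properties, the last integral is bounded by a constant that depends only on $n$. This proves \eqref{eq-MT}.

Conversely, suppose that the supremum in \eqref{eq-MT} is $C<\infty$. Let $K\subset B$ be compact and $0<r<\Mod(K,B)$. Lemma \ref{lem-cont}, with $\theta=t=1$ and with $1/r$ in place of $\kappa$, gives a continuous $u\in\cT(B)$ with $u=-1$ on $K$ and $I(u)\le r^{-n}$. Testing \eqref{eq-MT} on $r^{n/(n+1)}u$ yields $\mu(K)e^{\kappa r}\le C$. So \eqref{eq-VC} holds on $B$. As in Section \ref{sec-converse}, the sets $K_t$ attached to a minimizer then give $\kappa^n\le\hvol(x,X)$.
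\end{proof}

\end{document}
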